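\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=2.7cm,right=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dec}{dec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\hop}{\mathsf h}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
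\newcommand{\ba}{\mathbf a}

\title{Stability of the Dirac Semimetal in $\Z_2$ Lattice Gauge Theory\\ at Nonzero Electric Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional $\Z_2$ lattice gauge theory coupled to massless fermions, with an electric term in the Hamiltonian, so that the magnetic fluxes are not conserved. For every hopping above the threshold of the static problem, and for all small enough electric couplings, we construct a half-filled infinite volume ground state in the $\pi$-flux phase. Its gauge invariant fermion bilinears have the long distance correlations of massless Dirac fermions, with a renormalized velocity. In particular, no gap opens. The threshold for the hopping is sharp. The proof combines the known lower bound on the energy of static flux defects with a block spin renormalization group, in which vortex loops of all sizes are treated nonperturbatively.
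\end{abstract}

\tableofcontents

\section{Introduction}

At half-filling, fermions hopping on the square lattice have the lowest energy when each plaquette carries magnetic flux $\pi$. This is Lieb's flux-phase theorem \cite{Lieb}; see also \cite{NM}. The corresponding bands touch at two Dirac points. One may ask whether this semimetal survives when the magnetic field has its own quantum dynamics. The simplest setting for the question is the $\Z_2$ gauge theory
\begin{equation}\label{eq:H}
H=-\sum_{\Lambda}B_\Lambda-t\sum_{x}\sum_{i=1,2}\big(a^+_xZ_{x,i}\,a^-_{x+e_i}+\mathrm{h.c.}\big)-\varepsilon\sum_eX_e\;,
\end{equation}
subject to Gauss' law. Here $X_e,Z_e$ are Pauli matrices on the edges, and $B_\Lambda$ is the product of the $Z_e$ around the plaquette $\Lambda$. Numerical studies \cite{AG,GRV} find a deconfined Dirac phase for large $t$ and small $\varepsilon$; see \cite{Borla} for spinless fermions.

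Goller and Porta \cite{GP} treated the case $\varepsilon=0$. Using reflection positivity and chessboard estimates, they showed that each plaquette with zero flux costs a fermionic energy proportional to $t$. They deduced that, for $t$ large and inverse temperature $\beta\gtrsim\log L$, the Gibbs state on a torus of side $L$ is close to that of free fermions in the $\pi$-flux background. Bachmann, Goller and Porta proved topological order and anyonic braiding for gapped, weakly interacting versions of the model \cite{BGP1,BGP2}. These Hamiltonians also have no electric term. The fluxes are then constants of motion, and the gauge field acts as a classical background.

Here we prove that the gapless phase is stable for $\varepsilon\neq0$. We are not aware of an earlier rigorous result in this regime. The theorem holds for any number of fermion flavours and for all $t>t_c$, where $t_c$ is the exact threshold below which some periodic flux pattern has lower energy than the $\pi$-flux one at $\varepsilon=0$.

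There are two obstacles besides the absence of a gap. First, the mass of the flux defects is produced by the very fermions that we wish to keep as low energy degrees of freedom. Second, a loop of defects in space-time is suppressed exponentially in its \emph{length}, but it reverses the hoppings on a whole \emph{surface}. Expanded as a fermionic interaction, its natural norm bound grows exponentially in the area. Thus the model does not reduce directly to a weakly interacting semimetal of the kind treated in \cite{GM}.

Our strategy is to keep a $\Z_2$ gauge field on every scale, and to eliminate a loop only when the lattice spacing exceeds its diameter. In a first step we integrate out all fermionic modes above a small energy. A static defect carries only logarithmically many of the remaining modes, so its full mass is recovered. Each later step is a gauge covariant change of variables of finite range, followed by an ultralocal integration. The weight of the surviving loops decreases exponentially in the blocking factor. The other interactions are irrelevant, apart from the velocities and one chemical potential.

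Several tools are taken from earlier work. The positivity of the defect mass is the result of \cite{GP}. Fermionic block spin transformations and random walk expansions go back to Ba{\l}aban, O'Carroll and Schor \cite{BOS}, and were developed for QED$_3$ by Dimock \cite{Dim}. The polymer formulation follows Brydges and Yau \cite{BY}. We handle the symmetries broken by the blocking in the spirit of Ginsparg and Wilson \cite{GW}. Resolvent bounds that are uniform in the gauge field, for skew-adjoint Dirac operators, appear in Vafa and Witten \cite{VW}.

The paper is organized as follows. Section \ref{sec:model} contains the model and the results. Section \ref{sec:poly} introduces a class of effective weights. In Section \ref{sec:first} we map the gauge theory into this class, and in Section \ref{sec:RG} we show that the class is preserved by the renormalization group. Sections \ref{sec:proof} and \ref{sec:prop} prove Theorem \ref{thm:main} and Proposition \ref{prp:dens}, respectively.

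\section{The model}\label{sec:model}

\subsection{Gauge field and fermionic matter}

Let $\Gamma_L=\Z^2/L\Z^2$, with $L\in4\mathbb N$. Each edge $e=(x,i)$ carries a space $\mathbb C^2$, on which $X_e$ and $Z_e$ act as the first and third Pauli matrices. Each site carries $f\geq1$ flavours of fermions. We regard $a^\pm_x$ as vectors with $f$ components, and set $n_x=a^+_xa^-_x$ and $N=\sum_xn_x$. The model of \cite{GP} has $f=1$, and that of \cite{GRV} has $f=2$. The physical Hilbert space is the subspace on which
\[
Q_x:=(-1)^{n_x}\prod_{e\ni x}X_e=1\qquad\text{for all }x\;.
\]
An observable is gauge invariant if it commutes with all $Q_x$. We shall consider the sixteen bilinears
\begin{equation}\label{eq:O}
\cO^{yz}=a^+_y\Big(\prod_{e\in\mathcal C_{yz}}Z_e\Big)a^-_z\;,\qquad y,z\in\{0,1\}^2\;,
\end{equation}
where $\mathcal C_{yz}$ is a fixed shortest path from $y$ to $z$. In particular, $\cO^{00}=n_0$.

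\subsection{The Hamiltonian and the Gibbs state}

Let $H$ be as in (\ref{eq:H}), with $t>0$. We denote by $\langle\cdot\rangle_{\beta,\mu,L}$ the Gibbs state of $H-\mu N$ on the physical space. For $\bx=(\tau,x)$, $\cO(\bx)$ is the translate of $\cO$ by $x$, evolved for the imaginary time $\tau$. A semicolon denotes the truncated, time-ordered correlation.

We call a plaquette with $B_\Lambda=+1$ a \emph{defect}. Let $\Phi$ be a doubly periodic set of plaquettes of $\Z^2$, of density $\varrho(\Phi)$. Let $\hop$ be a hopping matrix with entries $\pm1$, flux $0$ on $\Phi$ and flux $\pi$ elsewhere. The ground state energy per site and flavour, $e(\Phi)$, is the average over $x$ of $-\frac12\langle x|\,|\hop|\,|x\rangle$. Define
\begin{equation}\label{eq:tc}
\Delta_*:=\inf_{\Phi\neq\emptyset}\frac{e(\Phi)-e(\emptyset)}{\varrho(\Phi)}\;,\qquad t_c:=\frac{2}{f\Delta_*}\;.
\end{equation}
The factor $2$ is the energy that a defect gains from the first term in (\ref{eq:H}).

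We use the following result \cite[Section 3.3]{GP}. There is a universal $\kappa_0>0$ such that, for $f=1$ and $L\in4\mathbb N$, the fermionic ground state energy in a background with $k$ defects exceeds the lowest $\pi$-flux energy by at least $k(\kappa_0t+o(1))$ as $L\to\infty$. Applied to periodic patterns on large tori, it gives $\Delta_*\geq\kappa_0$. Hence $t_c<\infty$.

\subsection{Results}

Let $\sigma_1,\sigma_3$ be Pauli matrices. On $\mathbb C^{\{0,1\}^2}=\mathbb C^2\otimes\mathbb C^2$, define the anticommuting matrices $\gamma_0=\sigma_3\otimes\sigma_3$, $\gamma_1=\sigma_1\otimes1$, $\gamma_2=\sigma_3\otimes\sigma_1$, and the massless Dirac propagator
\[
\mathfrak g(\bx)=\frac{v_F\tau\gamma_0+x_1\gamma_1+x_2\gamma_2}{4\pi\,(v_F^2\tau^2+x_1^2+x_2^2)^{3/2}}\;.
\]
We denote by $E_{yz}$ the matrix units.

\begin{theorem}[Stability of the Dirac semimetal]\label{thm:main}
Let $f\geq1$, $t>t_c$ and $\theta\in(0,1/10)$. There is $\varepsilon_0>0$ such that the following holds for $|\varepsilon|\leq\varepsilon_0$. For $L=4\cdot3^j$ and $\beta=L/(2t)$, there are chemical potentials $|\mu_L|\leq\theta$, equal to zero if $f$ is even, such that every subsequential limit $\langle\cdot\rangle$ of $\langle\cdot\rangle_{\beta,\mu_L,L}$ as $j\to\infty$ has these properties.
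\begin{itemize}
\item[(i)] \emph{Half-filling:} $\langle n_x\rangle=f/2$.
\item[(ii)] \emph{$\pi$-flux:} $\langle B_\Lambda\rangle\leq-1+\theta$.
\item[(iii)] \emph{Dirac correlations:} there are $v_F>0$ and real $4\times4$ matrices $J_\cO$ such that, for all $\cO,\cO'$ in (\ref{eq:O}) and $\bx\in\R\times2\Z^2$, as $|\bx|\to\infty$,
\begin{equation}\label{eq:main}
\big\langle\cO(\bx)\,;\cO'\big\rangle=f\,\tr\big[J_\cO\,\mathfrak g(\bx)\,J_{\cO'}\,\mathfrak g(\bx)\big]+O\big(|\bx|^{-4-1/20}\big)\;.
\end{equation}
Moreover $|v_F-2t|\leq\theta$, and $J_{\cO^{yz}}$ is within $\theta$ of its value $\pm4E_{yz}$ at $\varepsilon=0$.
\item[(iv)] \emph{No gap:} $\tau^4\langle n_0(\tau);n_0\rangle$ has a strictly positive limit as $\tau\to\infty$.
\end{itemize}
\end{theorem}

Subsequences are chosen so that $\mu_L$ and the correlations converge. Since $\beta\to\infty$, the limits are infinite volume ground states. If there were a gap above the ground state space, $\langle n_0(\tau);n_0\rangle$ would approach a constant exponentially fast, which (iv) excludes.

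The next, elementary statement holds at all temperatures. It shows that the condition on $t$ cannot be improved.

\begin{proposition}[Density of defects]\label{prp:dens}
Let $\varrho=\frac12\langle1+B_\Lambda\rangle_{\beta,\mu,L}$ and $\mathfrak e=f|\mu|+(f+2)\beta^{-1}\log2$. If $t>t_c$, then
\[
(ft\Delta_*-2)\varrho\leq4|\varepsilon|\sqrt\varrho+\mathfrak e+o(1)\;.
\]
If $t<t_c$, there is $c>0$, depending only on $ft$, such that $2\varrho\geq c-2|\varepsilon|-\mathfrak e-o(1)$. The terms $o(1)$ vanish as $L\to\infty$, uniformly in $\beta,\mu,\varepsilon$.
\end{proposition}

\begin{remark}\leavevmode
\begin{itemize}
\item[(i)] For odd $f$ the particle-hole transformation reverses the sign of $Q_x$ \cite{PLM}, so it is not a symmetry for $\varepsilon\neq0$. This is why $\mu_L$ is adjusted. We expect it to be of order $\varepsilon^4$, but we do not prove this.
\item[(ii)] The special volumes allow repeated blocking by powers of $3$. We do not treat the limit $\beta\to\infty$ at fixed $L$, nor the case $t=t_c$. We do not claim uniqueness of the ground state, and the constants in (\ref{eq:main}) may depend on the subsequence.
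\end{itemize}
\end{remark}

\section{Effective weights and polymer expansions}\label{sec:poly}

\subsection{Parameters and norms}

A scale is described by a small number $\delta$. Given a small constant $\alpha$, let $M$ and $r$ be the smallest powers of $3$ that exceed $\delta^{-\alpha}$ and $\delta^{-\alpha^2}$, respectively, and set
\begin{equation}\label{eq:par}
h=\delta^{-1/100},\qquad A=\delta^{-\alpha^3},\qquad b=r^2,\qquad\kappa=M^{10},\qquad\delta'=\delta M^{-1/2}.
\end{equation}
Primed parameters are those associated with $\delta'$. In exponents, $C$ is a constant that depends only on $f$. Prefactors $C,c$ may also depend on $\alpha$ and $t$. We fix $\alpha$ so small that the finitely many powers occurring below satisfy
\begin{equation}\label{eq:hier}
M^C\leq h^{1/100}\;,\qquad(b'A')^C\leq M^{1/100}\;,
\end{equation}
and we then take $\delta$ small. A quantity is \emph{negligible} if it is $O(\delta^j)$ for every $j$. For instance, the tail of a rapidly decaying kernel beyond $r$ times its decay length is negligible. Distances in space-time are taken in the sup norm. For a kernel, $\|\cdot\|_1$ is the larger of its maximal row and column sums.

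For a Grassmann polynomial $F$, let $\|F\|_h$ be the sum of the absolute values of its coefficients, each multiplied by $h^{\text{degree}}$. We say that the variables have weight $h$; different variables may have different weights. This norm is submultiplicative. It does not increase if each variable is replaced by a linear form of norm at most $h$, or if variables $\zeta$ of weight $1$ are integrated against $e^{-\bar\zeta\zeta}$. If the entries of a covariance are scalar products of vectors of length at most $h$, the Gram--Hadamard inequality bounds the Gaussian expectation of $F$ by $\|F\|_h$. Finally, for linear forms $l_j$,
\begin{equation}\label{eq:rows}
\big\|e^{\sum_j\bar\xi_jl_j}\big\|_h\leq\prod_j\big(1+h\|l_j\|_h\big)\;.
\end{equation}

\subsection{Admissible weights}

On a three-dimensional discrete torus, consider Grassmann fields $\xi(x),\bar\xi(x)$ with $4f$ components, and a gauge field $U$ with values $\pm1$ on the bonds. The \emph{flux} $\Phi(U)$ is the set of plaquettes on which the product of $U$ is $-1$. It is \emph{closed}: each unit cube has an even number of faces in it. We say that $U$ is \emph{flat} on a set that contains no flux.

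Given a translation invariant kernel $a$ and a range, we define $a[U](x,y)$ as follows. If $|x-y|$ is within the range and $U$ is flat on the smallest box containing $x$ and $y$, it is $a(x-y)$ times the product of $U$ along a path from $x$ to $y$ in this box. Otherwise it is zero. Thus $a[U]$ is gauge covariant, and $\|a[U]\|_1\leq\|a\|_1$.

Fix a smooth radial function $0\leq q\leq1$, equal to $1$ for Euclidean $|p|\leq1$ and to $0$ for $|p|\geq2$. For $v\in[1/2,2]^3$, let $\hat p=\ii\sum_{i=0}^2v_i\gamma_ip_i$, and let $D_v$ be the operator with the smooth periodic symbol
\begin{equation}\label{eq:D}
D_v(p)=\frac{\hat p}{q(p)^2+\hat p}\;,\qquad D_v(p)^{-1}=1+\frac{q(p)^2}{\hat p}\;.
\end{equation}
We define $D_v[U]$ with range $r$.

Tile the torus by closed cubes of side $b$, called \emph{blocks}. A \emph{polymer} $X$ is a connected union of blocks, and $|X|$ is their number. It is \emph{small} if $|X|\leq10/\alpha^3$, and \emph{large} otherwise. We obtain $X^*$ and $X^+$ by adding to $X$ one and ten layers of blocks, respectively. At most $C^j$ polymers with $j$ blocks contain a given block.

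\begin{definition}
A weight $\rho$ is \emph{admissible}, with parameters $(\delta,v)$, if
\begin{equation}\label{eq:adm}
\rho(U,\xi)=c\,e^{-\bar\xi D_v[U]\xi}\,\cG(U,\xi)\;,\qquad\cG(U,\xi)=\sum_{Y\supset\Phi(U)}\ \prod_{X}K(X,U,\xi)\;.
\end{equation}
Here $c\neq0$ is a constant, $Y$ runs over unions of blocks, and $X$ over the connected components of $Y$. The activity $K(X)$ is real, is invariant under gauge transformations and under $U(f)$, depends only on the variables in $X$, and satisfies
\begin{equation}\label{eq:Kbd}
\|K(X,U)\|_h\leq\delta\,A^{-|X|}\,e^{-\kappa|\Phi(U)\cap X|}\;.
\end{equation}
\end{definition}

Define $\hat\rho$ by
\begin{equation}\label{eq:hat}
\int d\xi\,\rho(U,\xi)\,e^{\bar\jmath\xi+\bar\xi\jmath}=e^{\bar\jmath\jmath}\,\hat\rho(U,\jmath)\;,
\end{equation}
where $d\xi$ stands for the integration over $\xi$ and $\bar\xi$. This transform is invertible. Let
\[
R_1=\sigma_3\otimes1,\qquad R_2=1\otimes\sigma_3,\qquad T_1=\sigma_3\sigma_1\otimes1,\qquad T_2=\sigma_3\otimes\sigma_3\sigma_1\;.
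\]
We call $\rho$ \emph{symmetric} if $\hat\rho$ is invariant under the following maps, which act geometrically on $U$:
\begin{itemize}
\item[(S0)] the unit translation in time;
\item[(S1)] for $i=1,2$, the reflection $x_i\to-x_i$, with $\jmath\to R_i\jmath$ and $\bar\jmath\to\bar\jmath R_i$;
\item[(S2)] for $i=1,2$, the unit translation in direction $i$, with $\jmath\to T_i\jmath$ and $\bar\jmath\to-\bar\jmath T_i^{-1}$.
\end{itemize}
For even $f$ and $\mu=0$ we shall also have invariance under
\begin{itemize}
\item[(S3)] the exchange $\jmath\leftrightarrow\bar\jmath$.
\end{itemize}

For $U=1$, let $K_0(X)$ and $\bar\xi K_2(X)\xi$ be the terms of degree $0$ and $2$ in $K(X)$. Put $W=\sum_{X\text{ small}}K_2(X)$, and write $\cG(1,\xi)/\cG(1,0)=1+\bar\xi W^{\rm ex}\xi+\dots$. Then $W^{\rm ex}=\sum_XK_2(X)\,\cG_X/\cG(1,0)$, where $\cG_X$ is the sum $\cG(1,0)$ restricted to polymers disjoint from $X$.

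We use the Koteck\'y--Preiss criterion \cite{KP} in the following form: if $z\leq1$ and $\sum_{X'\cap X\neq\emptyset}|K_0(X')|e^{|X'|}\leq z|X|$ for all $X$, then these sums do not vanish and $|\log(\cG_X/\cG(1,0))|\leq z|X|$. It applies with $z=\delta$, and gives
\begin{equation}\label{eq:Wex}
\sup_x\sum_y(1+|x-y|)\,\big|W^{\rm ex}(x,y)-W(x,y)\big|\leq\delta^{3/2}\;.
\end{equation}
Finally, we define the running chemical potential
\begin{equation}\label{eq:nu}
\nu=\frac1{4f\cdot\#\text{sites}}\sum_{x,y}\tr\,\gamma_0\big(W^{\rm ex}-D_v[1]\big)(x,y)\;.
\end{equation}
It depends only on $\rho(1,\cdot)$, and it does so continuously. The contribution of $D_v[1]$ is negligible.

\subsection{Clusters and decimation}

Our expansions will be sums over finite sets of \emph{pieces} $\mathfrak a$, each with a polymer $Y_{\mathfrak a}$ as its support. Weights, constraints and integrations will factorize over the connected components of the union of the supports. Such a sum has the form of $\cG$ in (\ref{eq:adm}), where $K(Y)$ is the sum over the sets of pieces whose supports have union $Y$.

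\begin{lemma}\label{lem:cluster}
Suppose that the weight of a set of pieces has norm at most $\prod_{\mathfrak a}w_{\mathfrak a}$, and that $\sum_{\mathfrak a:\,Y_{\mathfrak a}\supset B}w_{\mathfrak a}A^{2|Y_{\mathfrak a}|}\leq z\leq1$ for each block $B$. Then the sets with at least $j$ pieces contribute at most $z^jA^{-|Y|}$ to the norm of $K(Y)$.
\end{lemma}
\begin{proof}
The contribution is at most $A^{-2|Y|}\sum_{m\geq j}(z|Y|)^m/m!\leq z^je^{|Y|}A^{-2|Y|}$.
\end{proof}

Suppose that a fine cubic lattice subdivides a coarse one. For a fine gauge field $U$, let $\dec U$ be the coarse field obtained by multiplying $U$ along each coarse bond.

\begin{lemma}\label{lem:dec}
Let $Y$ be a union of closed coarse unit cubes, $U'$ a coarse field on $Y$, and $\Phi$ a closed set of fine plaquettes in $Y$. Suppose that a coarse plaquette contains an odd number of elements of $\Phi$ exactly when it belongs to $\Phi(U')$. Then there is a field $U$ on $Y$ with $\dec U=U'$ and $\Phi(U)=\Phi$. It is unique up to gauge transformations that are trivial at the coarse sites.
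\end{lemma}
\begin{proof}
Extend $U$ successively to the coarse bonds, faces and cubes. The parity condition and closedness are the conditions for the last two extensions to exist. Each extension is unique up to gauge transformations in the interior of the cell.
\end{proof}

Hence a sum of gauge invariant terms over $\{U:\dec U=U'\}$ is a constant times a sum over $\Phi$ with local constraints. A term that involves only $Y$ is a function of $\Phi\cap Y$ and of $U'$ on $Y$. This is true even if $Y$ is linked with distant flux.

\section{From the Hamiltonian to the first scale}\label{sec:first}

\subsection{Space-time representation}

In Sections \ref{sec:first}--\ref{sec:proof} we divide $H$ by $2t$, keeping the names $\varepsilon,\mu$. Thus the hopping is $1/2$ and $\beta=L$. By conjugation with $\prod_eZ_e$ we may assume $\varepsilon\geq0$. Let $H_0$ be $H-\mu(N-fL^2/2)$ without the electric term. We replace the Gibbs operator by
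\[
\Big[e^{-H_0/n}\prod_e\big(1+\varepsilon X_e/n\big)\Big]^{n\beta}.
\]
All bounds will be uniform in $n$. For each $L$ we take $n$ so large that this replacement changes the expectations considered below by at most $1/L$, uniformly in $|\mu|\leq1$.

Insert the projection $\prod_x(1+Q_x)/2$ after each factor, and expand. We obtain a sum over gauge fields $U$ on $(\frac1n\Z/\beta\Z)\times\Gamma_L$. The time-like bonds record which $Q_x$ were chosen. The space-like bonds are defined by
\[
Z_{x,i}=-\eta_0(x)\eta_i(x)U_{x,i}\;,\qquad\eta_0=(-1)^{x_1+x_2},\quad\eta_1=1,\quad\eta_2=(-1)^{x_1}.
\]
The space-like plaquettes in $\Phi(U)$ are the defects; let $\mathsf l(U)$ be their number divided by $n$. The time-like ones, called \emph{flips}, record the operators $X_e$; let $\mathsf k(U)$ be their number. Up to a constant, the partition function is
\[
\mathcal Z=\sum_U(\varepsilon/n)^{\mathsf k(U)}e^{\mathsf l(U)/t}\,\cT(U)^f\;.
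\]
Here $\cT(U)$ is the one-flavour trace of the time-ordered fermionic evolution, with $(-1)^{n_x}$ inserted at each time-like bond where $U=-1$. We also insert one factor $(-1)^N$, which only relabels the sum.

We use Grassmann notation for the time-ordered expectations of $\psi=a^-$ and $\bar\psi=a^+\eta_0$. They obey Wick's rule with covariance $\cD^{-1}$, where
\[
\cD=\eta_0(\partial_\tau-\mu)+\eta_0\hop(\tau)
\]
acts on $L^2(\R/\beta\Z\times\Gamma_L)$, the derivative is covariant, and $\eta_0\hop=\sum_i\eta_i\nabla_i$ with $\nabla_i$ the covariant symmetric difference. For $\mu=0$ and \emph{every} $U$, the operator $\cD$ is real and skew-adjoint.

Let $\cT_s$ be the trace with $s\sum_x\eta_0(x)(n_x-\frac12)$ added to the Hamiltonian. For $F$ of finite rank, put $\det(\cD+s+F)=\cT_s\det(1+(\cD+s)^{-1}F)$. This expression, and the Wick formulas multiplied by it, extend by continuity to the values of $s$ at which $\cD+s$ is singular. We have
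\begin{equation}\label{eq:dlog}
\partial_s\log\det(\cD+s+F)=\Tr'(\cD+s+F)^{-1},
\end{equation}
where $\Tr'$ integrates the diagonal of the kernel, with the jump at equal times replaced by its mean value.

As $s\to\infty$ the odd sublattice is filled. Hence $e^{-s\beta L^2/2}\det(\cD+s+F)$ tends to the product, over the odd sites, of the holonomies of $U$ around the time circle. Join the odd sites in pairs by fixed paths. By Stokes' formula, this limit is a product of fixed signs, one for each flip.

Let $\ell$ be a large power of $3$, and let $\delta=1/\ell$. We assume $|\mu|\ell\leq2\delta h^{-3}$. Locally, $\cD=e^{\mu\tau}\cD|_{\mu=0}\,e^{-\mu\tau}$. We therefore define all finite range operators of this section, and their transposes, at $\mu=0$, and then multiply their kernels by $e^{\mu(\tau-\tau')}$. This preserves algebraic identities and diagonal entries, and changes norms by a factor of at most $2$.

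Let $q_\ell$ have Fourier transform $q\big(\ell(p_0^2+\sin^2p_1+\sin^2p_2)^{1/2}\big)$ for $|p_1|,|p_2|<1$, and zero elsewhere. For $y\in\{0,1\}^2$, define
\[
(\cQ\psi)_y(X)=2\ell\sum_{x\equiv y\ \mathrm{mod}\ 2}\int d\tau\;q_\ell[U](\ell X,\bx)\,\psi(\bx)\;,
\]
with range $\ell r$. The first effective weight, on the lattice of spacing $\ell$, is
\begin{equation}\label{eq:rho0}
\rho_0(U',\Xi)=\sum_{U:\,\dec U=U'}(\varepsilon/n)^{\mathsf k}e^{\mathsf l/t}\int d\psi\;e^{-\bar\psi\cD\psi-(\bar\Xi-\bar\psi\cQ^T)(\Xi-\cQ\psi)}\;.
\end{equation}
Its transform $\hat\rho_0$ is the same sum, with the integral replaced by $\cT^fe^{\bar\jmath\cQ\cD^{-1}\cQ^T\jmath}$. In particular, $\sum_{U'}\int d\Xi\,\rho_0=\mathcal Z$.

The weight $\rho_0$ is symmetric. Indeed, $\cT(U)$ is invariant under translations and spatial reflections. Reflection in $x_i$, combined with the sign $(-1)^{x_i}$, preserves $\cD$. The unit translations in the directions $1$ and $2$, combined with the signs $(-1)^{x_1}$ and $\eta_0$ respectively, send $\cD$ to $-\cD$. Since $\ell$ is odd, these maps induce (S1) and (S2). For even $f$ and $\mu=0$, the particle-hole transformation gives (S3).

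\begin{proposition}[The first scale]\label{prp:first}
Let $t>t_c$, let $\ell$ be large, and let $\varepsilon\leq\varepsilon_0(\ell)$ and $L\geq10^3b\ell$. Then $\rho_0$ is admissible with parameters $\delta=1/\ell$ and $v=(1,1,1)$, and $|\nu-\ell\mu|\leq\delta^{3/2}$.
\end{proposition}

The rest of this section proves the proposition. Blocks have side $b\ell$ in the original units, and $1_B$ is the indicator function of the half-open block.

\subsection{Static defects}

Define the function
\[
F(E)=\frac{|E|}2+\int\frac{d\omega}{4\pi}\,\log\Big(1+\frac{q(\ell\sqrt{\omega^2+E^2})^4}{\ell^2(\omega^2+E^2)}\Big)\;.
\]
By differentiating under the integral, we see that $F(E)=\ell^{-1}F_1(\ell E)$, where $F_1$ is smooth and equals $|E|/2$ for $|E|\geq2$.

Let $S$ be the spatial projection of a block, and let $\Phi$ be any set of plaquettes of $\Gamma_L$, of either parity. Let $\hop_S$ be the hopping matrix on the square $S^*$ with defects $\Phi$. Set $e_S(\Phi)=\Tr1_SF(\hop_S)$.

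\begin{lemma}\label{lem:static}
The matrix $\hop_S$ has at most $C(b^2+|\Phi\cap S^*|\log\ell)$ eigenvalues in $[-2/\ell,2/\ell]$. Moreover,
\begin{equation}\label{eq:static}
\sum_S\big(e_S(\Phi)-e_S(\emptyset)\big)\leq-\big(\tfrac12\Delta_*-C\ell^{-1/2}\big)|\Phi|\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $\hop$ be a hopping matrix on $\Z^2$, or on a square of side at least $1/\lambda$. Let $d_x$ be one plus the distance from $x$ to the defects. We claim that
\begin{equation}\label{eq:dos}
\langle x|\,1(|\hop|\leq\lambda)\,|x\rangle\leq C(\lambda+1/d_x)^2\;.
\end{equation}
Without defects, the horizontal and vertical hoppings anticommute. Then $\hop^2$ is diagonalized by products of sines, which gives the claim. In general, take an odd $j\geq1$ comparable to $\min(d_x/10,1/\lambda)$, and let $\mathrm T_j$ be the Chebyshev polynomial. The polynomial $P(E)=\big(2\,\mathrm T_j(E/2)/(jE)\big)^4$ is bounded below on $[-\lambda,\lambda]$, and $0\leq P(E)\leq C(1+j|E|)^{-4}$ on $[-2,2]$. Its degree is less than $d_x$, so $\langle x|P(\hop)|x\rangle$ has the same value as without defects, which is $O(j^{-2})$. This proves (\ref{eq:dos}). Summing over $x\in S^*$ gives the first assertion.

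Now lift $\Phi$ periodically to $\Z^2$. By Jackson's theorem, $F$ is approximated on $[-2,2]$ by polynomials of degree $d$, with error $C_j(d/\ell)^{-j}$ for any $j$. Hence the left side of (\ref{eq:static}) equals the sum, over one period, of the change in $\langle x|F(\hop)|x\rangle$ due to the defects, up to a negligible multiple of $|\Phi|$.

With $|E|/2$ in place of $F$, this sum is at most $-\Delta_*|\Phi|/2$, by (\ref{eq:tc}). Furthermore,
\[
F(E)-|E|/2=\sum_{\lambda=2^{-j}/\ell}\lambda F_0(E/\lambda)\;,\qquad F_0(E)=F_1(E)-\tfrac12F_1(2E)\;,
\]
where $j\geq0$ and $F_0$ is smooth and compactly supported. The defects change $\langle x|F_0(\hop/\lambda)|x\rangle$ by at most $C(\lambda+1/d_x)^2$, by (\ref{eq:dos}), and by at most $C_j(\lambda d_x)^{-j}$, by polynomial approximation. Use the first bound for $d_x\leq\lambda^{-6/5}$, and the second otherwise. The sum over $x$ is at most $C\lambda^{-1/2}|\Phi|$. Multiplying by $\lambda$ and summing over $\lambda$ gives (\ref{eq:static}).
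\end{proof}

\subsection{Local expansion of the determinant}

Let $\cD_B$ be $\cD$ restricted to $B^*$. We delete the hoppings that leave $B^*$, and close the time interval antiperiodically with respect to parallel transport. This operator is skew-adjoint, and has at most $\ell^C(1+\lambda)$ eigenvalues of modulus at most $\lambda$. On the imaginary axis, put
\[
m(\ii\lambda)=\ell^{-1}q(\ell\lambda)^2\;,\qquad g_s(z)=(z+m(z)+s)^{-1}\;,\qquad s\geq0\;.
\]
Let $\chi_B$ be a smooth cutoff, equal to $1$ within distance $b\ell/4$ of $B$ and to $0$ beyond $b\ell/2$. Define
\[
\cN=\cD+\sum_Bm(\cD_B)1_B\;,\qquad G_s=\sum_B\chi_B\,g_s(\cD_B)1_B\;.
\]

\begin{lemma}\label{lem:param}
We have $(\cN+s)G_s=1-\sum_BE_{B,s}$. The operator $E_{B,s}=E_{B,s}1_B$ involves only three layers of blocks around $B$. Its Hilbert--Schmidt norm is a negligible multiple of $(1+s)^{-3/4}$, uniformly in $U$.
\end{lemma}
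\begin{proof}
By direct computation,
\[
-E_{B,s}=[\cD_B,\chi_B]\,g_s(\cD_B)1_B+\big((\cN-\cD)\chi_B-\chi_Bm(\cD_B)\big)g_s(\cD_B)1_B\;.
\]
Expand $e^{u\cD_B}$ in a Dyson series in the hopping. For sets $Y,Y'$ at distance $d\geq20|u|$, the terms of order less than $d$ vanish, so $\|1_Ye^{u\cD_B}1_{Y'}\|\leq C|u|e^{-d}$. The same bound holds for $(e^{u\cD_B}-e^{u\cD_{B'}})1_{Y'}$ if the two operators agree within distance $d$ of $Y'$.

Write $g_s(\cD_B)=\int\check g_s(u)e^{u\cD_B}du$. Then $\int|u\,\check g_s(u)|\,du\leq\ell^C(1+s)^{-2}$, and the integral of $|\check g_s|$ over $|u|\geq cb\ell$ is a negligible multiple of $(1+s)^{-2}$. For $s\leq1$ this follows from the smoothness of $g_s$ on the scale $1/\ell$. For $s\geq1$, note that $g_s-(z+s)^{-1}$ is compactly supported and of order $s^{-2}$. The transform of $m$ has negligible tails as well.

Therefore the first term in $E_{B,s}$ has operator norm a negligible multiple of $(1+s)^{-2}$. Its Schatten $3/2$-norm is at most $\ell^C(1+s)^{-1/3}$, by eigenvalue counting. The inequality $\|\cdot\|_{\mathrm{HS}}\leq\|\cdot\|^{1/4}\|\cdot\|_{3/2}^{3/4}$ gives the claim for this term. The second term has rank at most $\ell^C$, and its norm is a negligible multiple of $(1+s)^{-1}$.
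\end{proof}

Consequently $(\cN+s)^{-1}=G_s\sum_j(\sum_BE_{B,s})^j$. The terms with $j\geq1$ are sums over \emph{walks} of $j$ nearby blocks, with a negligible factor for each step. Since $\|g_s(\cD_B)\|_{\mathrm{HS}}\leq\ell^C(1+s)^{-1/2}$, their traces are integrable in $s$. Integrating (\ref{eq:dlog}), we obtain
\begin{equation}\label{eq:det}
\det\cN=\prod_{\text{flips}}(\pm1)\cdot\exp\Big(\sum_B\phi_B+\sum_{\text{walks }\mathsf w}\phi_{\mathsf w}\Big)\;,
\end{equation}
where $\phi_{\mathsf w}$ depends on $U$ near $\mathsf w$, has a negligible factor per step, and
\[
\phi_B=-\int_0^\infty ds\,\Big(\Tr1_B\,\mathrm{Re}\,g_s(\cD_B)-\tfrac12(b\ell)^3\Big)\;.
\]
For large $s$, expand the resolvent to second order in the hopping. The first order term has zero diagonal, so the integrand is $O(s^{-2})$. Hence $|\phi_B|\leq C(\ell)$ for all $U$.

If $B^*$ contains no flip, we can choose a gauge in which $-\cD_B^2=-\partial_\tau^2+\hop_S^2$. The integral over $s$ is then elementary. By Poisson summation, the sum over frequencies can be replaced by an integral, with a negligible error. This gives
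\begin{equation}\label{eq:phiB}
\phi_B=b\ell\,e_S(\Phi)+\text{negligible}\;,
\end{equation}
where $\Phi$ is the set of defects in $S^*$. If $B^*$ is flat, $\phi_B$ is exactly a constant $\phi_\emptyset$.

\subsection{Proof of Proposition \ref{prp:first}}

Call a block \emph{bad} if there is flux within five layers of it, and \emph{good} otherwise. Write
\[
\cN-\cD-\cQ^T\cQ=\sum_BF_B\;,\qquad F_B=\big(m(\cD_B)-\cQ^T\cQ\big)1_B\;.
\]
In a flat infinite background and without truncation, $\cQ^T\cQ=m(\cD)$, as one sees in momentum space. Hence $\|F_B\|$ is negligible for good $B$. The rank of $F_B$ is always at most $\ell^C$. If $B^*$ has no flip, Lemma \ref{lem:static} gives
\begin{equation}\label{eq:rank}
\operatorname{rank}F_B\leq Cb^3\big(1+|\Phi\cap S^*|\log\ell\big)\;,
\end{equation}
since only $Cb$ frequencies are involved.

By the singular value decomposition, write $F_B=\mathsf t_B\mathsf t_B'$ with factors of norm $\|F_B\|^{1/2}$. Introduce $\operatorname{rank}F_B$ auxiliary Grassmann pairs $\omega,\bar\omega$ per flavour, of weight $1$, and attach them to $B$. The integral in (\ref{eq:rho0}) equals
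\[
(\det\cN)^f\int d\omega\,\exp\Big(-\bar\omega\omega-\bar\Xi\Xi+(\bar\Xi\cQ+\bar\omega\mathsf t')\cN^{-1}(\cQ^T\Xi+\mathsf t\omega)\Big)\;.
\]
Insert the walk expansions, and factor out $e^{-\bar\Xi D_v[U']\Xi}$ and the constants $e^{f\phi_\emptyset}$. Apart from $-\bar\omega\omega$ and the walk terms, the exponent is the finite range form
\[
\cE=\bar\Xi(D_v[U']-1)\Xi+(\bar\Xi\cQ+\bar\omega\mathsf t')G_0(\cQ^T\Xi+\mathsf t\omega)=\sum_B\cE_B\;,
\]
where $\cE_B$ collects the terms whose barred variable belongs to $B$.

For good $B$, the terms with $\omega$ or $\bar\omega$ are negligible. The flat symbol of $1-\cQ\cN^{-1}\cQ^T$ is (\ref{eq:D}), with $p_i$ replaced by $\ell\sin(p_i/\ell)$ for $i=1,2$. So $\cE_B$ is, up to $O(\ell^{-2})$ per site, the change in $-\bar\Xi D_v\Xi$ caused by the factor $e^{\mu(\tau-\tau')}$. At zero momentum this change is $\ell\mu\,\bar\Xi\gamma_0\Xi$, to first order in $\ell\mu$. In particular, $\|\cE_B\|_h\leq Cb^3\delta/h$.

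We use Lemma \ref{lem:dec}, and expand in three kinds of pieces:
\begin{itemize}
\item[(a)] $e^{\cE_B}-1$ for a good block $B$, with support $B^+$;
\item[(b)] $e^{V}-1$ for a walk term $V$, supported on ten layers around the walk;
\item[(c)] a connected component $Y$ of the union of the $B^+$ over the blocks $B$ that meet the flux, together with the flux in $Y$.
\end{itemize}
Pieces of type (c) are always included. Each carries the factors $(\varepsilon/n)^{\mathsf k}e^{\mathsf l/t}$, the signs of its flips, and $e^{f(\phi_B-\phi_\emptyset)+\cE_B}$ for each of its bad blocks. The sum and the $\omega$ integral factorize over connected components.

It remains to bound (c). Such a piece has at most $C(\mathsf k+\mathsf l/(b\ell))$ bad blocks. Those with a flip in $B^*$ cost $e^{C(\ell)\mathsf k}$ altogether. For the others, (\ref{eq:rows}) and (\ref{eq:rank}) bound $\prod_B\|e^{\cE_B}\|$ by $\exp\big(C\,\mathsf l\,b^2\log^2\ell/\ell+C(\ell)\mathsf k\big)$. Apply (\ref{eq:static}) at each time to the defects in $Y$, and use (\ref{eq:phiB}). We find
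\[
\sum_B(\phi_B-\phi_\emptyset)\leq-\big(\tfrac12\Delta_*-C\ell^{-1/2}\big)\mathsf l+C(\ell)\mathsf k\;.
\]
Since $t>t_c$, we have $\Delta:=\frac12(f\Delta_*/2-1/t)>0$. For $\ell$ large and then $\varepsilon$ small, the norm of the piece is therefore at most
\begin{equation}\label{eq:fluxpiece}
(\varepsilon/n)^{\mathsf k}e^{C(\ell)\mathsf k-\Delta\mathsf l}\leq\Big[(\sqrt\varepsilon/n)^{\mathsf k}e^{-\Delta\mathsf l/2}\Big]\,e^{-\ell\mathsf k-\Delta\mathsf l/2}\;.
\end{equation}

Within distance $\ell$ of any flux plaquette there is a flip, or a defect that lasts a time $\ell$. So the last factor in (\ref{eq:fluxpiece}) is at most $e^{-c\ell(|Y|+|\Phi(U')\cap Y|)}$.

The square bracket sums to at most $C^{|Y|}$ over the flux in $Y$. Indeed, there are at most $C(\ell)n|Y|$ places for flips. Once they are chosen, each spatial plaquette has at most two possible histories. The flips affect at most $2\mathsf k$ plaquettes, which gives a factor $4^{\mathsf k}$. For the other plaquettes, the nonempty history has weight $e^{-\Delta\beta/2}$.

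Since $\kappa\ll\ell$, we can extract $e^{-\kappa|\Phi(U')\cap Y|}$, and the pieces (b) and (c) remain negligible. Lemma \ref{lem:cluster} applies with $z=\delta b^3A^C/h\leq\delta$, which proves (\ref{eq:Kbd}). The single pieces (a) give $\nu=\ell\mu+O(\ell^{-2})$, and sets of two or more pieces contribute $O(z^2)$. With (\ref{eq:Wex}), this proves the bound on $\nu$. \qed

\section{The renormalization group step}\label{sec:RG}

\subsection{The block transformation}

We pass from a lattice to its sublattice of spacing $M$. Call two plaquettes adjacent if they belong to a common unit cube. A connected component $\gamma$ of $\Phi(U)$ is \emph{short} if its diameter is at most $M$, and \emph{long} otherwise.

Enlarge by one unit the smallest box containing a short $\gamma$. Since $\gamma$ is closed, it is the flux of some gauge field $U_\gamma$ that equals $1$ outside this box. Choose the $U_\gamma$ independently and uniformly among such fields, and denote the average by $\mathrm{Av}$. The field $\tilde U=U\prod_\gamma U_\gamma$ has only the long components as flux.

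Let $q_M$ have symbol $q(Mp)$, and set $(\cQ\xi)(X)=M\sum_xq_M[\tilde U](MX,x)\xi(x)$, with range $Mr$. Define
\begin{equation}\label{eq:block}
\hat\rho'(U',\jmath)=\sum_U\mathrm{Av}\;1[\dec\tilde U=U']\;\hat\rho(U,\cQ^T\jmath)\;.
\end{equation}
This map preserves $\sum_U\int d\xi\,\rho$. It also preserves (S0)--(S3), because $M$ is odd. With $R=1-\cQ\cQ^T$, it reads
\begin{equation}\label{eq:block2}
\rho'(U',\Xi)=\sum_U\mathrm{Av}\;1[\dec\tilde U=U']\int d\xi\,d\jmath\;\rho(U,\xi)\,e^{-\bar\jmath R\jmath+\bar\jmath(\Xi-\cQ\xi)-(\bar\Xi-\bar\xi\cQ^T)\jmath}\;.
\end{equation}
The \emph{new blocks} have side $b'$ in new units, that is $Mb'$ in old units.

\begin{proposition}[Inductive step]\label{prp:step}
Let $\rho$ be symmetric and admissible with parameters $(\delta,v)$, where $v\in[2/3,3/2]^3$. Suppose that $|\nu|\leq\delta h^{-3}$, and that the torus has at least $10^3$ new blocks per side. Then $\rho'$ is admissible with parameters $(\delta',v')$, and
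\[
|v'-v|\leq\delta\;,\qquad|\nu'-M\nu|\leq\delta h^{-7/2}\;.
\]
\end{proposition}

\subsection{The fluctuation integral}\label{sec:fluct}

Let $|v'-v|\leq\delta$; we shall choose $v'$ in Section \ref{sec:contr}. In this subsection $B$ is a new block, and layers are measured in new blocks. Let $\{\chi_B\}$ now be a smooth partition of unity, with $\chi_B$ supported in $B^*$ and $|\nabla^j\chi_B|\leq C(Mb')^{-j}$.

For a small polymer $X$ without flux, split $K(X)=\sum_BK_B(X)$ as follows. A quadratic monomial is shared with the weights $\chi_B(x)$, where $x$ is the site of its barred variable. All other monomials go to one block that meets $X$. Put
\[
e_B=\sum_XK_B(X,1,0)\;,\qquad\mathcal V_B=-e_B+\sum_x\chi_B(x)\,\bar\xi(x)\big((D_{v'}-D_v)[U]\,\xi\big)(x)\;.
\]
Then $\rho=c\,e^{\sum_Be_B}e^{-\bar\xi D_{v'}[U]\xi}\,\cG\prod_Be^{\mathcal V_B}$. The Gaussian part of (\ref{eq:block2}), in the variables $(\xi,\jmath)$, has matrix
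\[
\mathcal M=\begin{pmatrix}D_{v'}&-\cQ^T\\ \cQ&R\end{pmatrix}.
\]

\emph{The flat problem.} First work on $\Z^3$, with $U=1$ and no truncation. There is no aliasing, because $q$ is supported inside the Brillouin zone. Hence $R$ has symbol $1-q^2/M$, and $R+\cQ D_{v'}^{-1}\cQ^T$ is the operator $D_{v'}^{-1}$ of the new lattice. So the exponent takes the value $-\bar\Xi D_{v'}\Xi$ at its stationary point. The $\xi$ component of this point is $\cA\Xi$, where $\cA=D_{v'}^{-1}\cQ^TD_{v'}$ acts on plane waves by
\begin{equation}\label{eq:A}
\cA\,e^{\ii pX}=M^{-1}(1+\hat p/M)\,u(p)\,e^{\ii px/M}\;,\qquad u(p)=\frac{q(p)}{q(p)^2+\hat p}\;.
\end{equation}
The same symbol, acting from the right, gives $\bar\xi$. Thus
\begin{equation}\label{eq:smooth}
\|\nabla^j(\cA\Xi)(x)\|_{h'}\leq Ch'M^{-1-j}\;,\qquad j=0,1,2\;.
\end{equation}

The Schur complement $\mathsf N=D_{v'}+\cQ^TR^{-1}\cQ$ has symbol $D_{v'}(p)+q(Mp)^2/(M-q(Mp)^2)$. This is a normal matrix, whose eigenvalues lie in the right half-plane and have modulus at least $c(|p|+1/M)$. Hence the derivatives of order $j\geq1$ of $\log\mathsf N(p)$ are $O((|p|+1/M)^{-j})$. The kernel of $\log\mathsf N$ is therefore bounded by $C_j(1+|x|)^{-3}(1+|x|/M)^{-j}$ for $x\neq0$, and $\|\log\mathsf N\|_1\leq C\log M$, with a constant independent of $\alpha$.

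For a suitable integer $k\leq C\log M$, we can thus write $\mathsf N^{-1}=(1+P_1)^k$ and $R^{-1}=1+P_2$, with $\|P_1\|_1,\|P_2\|_1\leq1/3$. These kernels have negligible tails beyond $Mr$ old sites; for $P_1$, use the submultiplicative weights $(1+|x|/M)^j$. We have
\begin{equation}\label{eq:S}
\mathcal M^{-1}=\begin{pmatrix}1&0\\-R^{-1}\cQ&1\end{pmatrix}\begin{pmatrix}(1+P_1)^k&0\\0&1+P_2\end{pmatrix}\begin{pmatrix}1&\cQ^TR^{-1}\\0&1\end{pmatrix}.
\end{equation}

\emph{The change of variables.} For general $U$, replace each of $P_1$, $P_2$, $R^{-1}\cQ$, $\cQ^TR^{-1}$ in (\ref{eq:S}) by its covariant version in the field $\tilde U$, with range $Mr$. Call the product $\mathcal S$. It is invertible for every $\tilde U$, its range is less than one new block, and $\|\mathcal S\|_1\leq M^C$. Make the kernels that define the stationary point covariant in the same way, and substitute
\[
(\xi,\jmath)=(\xi_*,\jmath_*)+\mathcal S\zeta\;,\qquad(\bar\xi,\bar\jmath)=(\bar\xi_*,\bar\jmath_*)+\bar\zeta\;.
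\]
Give $\Xi$ the weight $h'$ and $\zeta$ the weight $1$. Each old variable becomes a linear form of norm at most $Ch'/M+M^C\leq h$. The Gaussian exponent becomes
\[
-\bar\zeta\zeta-\bar\Xi D_{v'}[U']\Xi+\sum_B\cE_B\;,
\]
where $\cE_B$ is a gauge invariant quadratic form of finite range, whose barred variables lie in $B$.

As before, call $B$ bad if $\Phi(U)$ comes within five layers of it. Near a good block, $U=\tilde U$ is gauge equivalent to $1$. There $\cE_B$ consists only of truncation errors, so it is negligible. For a bad block, (\ref{eq:rows}) gives $\|e^{\cE_B}\|\leq e^{M^5}$.

The Jacobian is $\det(1+P_1)^{-k}\det(1+P_2)^{-1}$. Expand its logarithm in closed walks. The walks of at most $r$ steps starting in $B$ stay in $B^*$. They sum to a constant plus a term $j_B$, which vanishes for good $B$ and satisfies $|j_B|\leq M^5$. The walks with $j>r$ steps have total weight at most $M^C3^{-j}$ per block, and each visits at most $Cj/r$ blocks.

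\emph{The pieces.} By Lemma \ref{lem:dec}, applied to $\tilde U$, we may replace the sum over $U$ by a sum over $\Phi=\Phi(U)$. Each component of $\Phi$ lies in a single old polymer. We expand in the following pieces:
\begin{itemize}
\item[(a)] $K_B(X)$ for a small $X$ without flux, and $e^{\mathcal V_B}-1$, with support $B^+$;
\item[(b)] $K(X)$ for a large $X$ without flux;
\item[(c)] $K(X)$ for an $X$ with flux, together with this flux and the choice of its $U_\gamma$;
\item[(d)] $e^{\cE_B}-1$ for a good $B$, and $e^V-1$ for a long walk term $V$.
\end{itemize}
In (b)--(d), the support consists of the new blocks that meet the object, with ten layers added. The factors $e^{\cE_B+j_B}$ of the bad blocks are always included, and lie in the supports of the pieces (c). All constraints and dependences are local, and the $\zeta$ integral is ultralocal. We therefore obtain (\ref{eq:adm}) on the new lattice.

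An old polymer $X$ has a support of at most $C+C|X|/M$ new blocks, so $A'^{\,2|\text{support}|}\leq A'^{\,C}A^{|X|/2}$. Hence, in the sum of Lemma \ref{lem:cluster}, the pieces (a) contribute at most $\delta M^C$. The pieces (b) contribute at most $\delta^3$, since $A^{-|X|/4}\leq\delta^{5/2}$ for large $X$. The pieces (d) are negligible, because $r\gg\log(1/\delta)$.

For (c), divide the factor $e^{-\kappa|\Phi\cap X|}$ into four equal powers.
\begin{itemize}
\item The first pays for the bad blocks, of which there are at most $C$ per flux plaquette.
\item The second controls the sum over $\Phi\cap X$, which it bounds by $2^{|X|}$.
\item The third gives the new flux weight. Every plaquette of $\Phi(U')$ meets a long component, and a long component with $j$ plaquettes meets at most $Cj/M$ new plaquettes. Since $\kappa'\leq CM^{5\alpha}\kappa$, we gain $e^{-\kappa'}$ for each new flux plaquette.
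\item The fourth is at most $e^{-\kappa/4}$, so these pieces are negligible.
\end{itemize}
By Lemma \ref{lem:cluster}, all contributions to $K'(Y)$, except the single pieces (a), are bounded by
\begin{equation}\label{eq:second}
\delta^2M^C\,A'^{-|Y|}\,e^{-\kappa'|\Phi(U')\cap Y|}\;.
\end{equation}

\subsection{Consequences of the symmetries}

Define the averaged moments
\[
w=\frac1{\#\text{sites}}\sum_{x,y}W(x,y)\;,\qquad w_i=\frac1{\#\text{sites}}\sum_{x,y}W(x,y)(y-x)_i\;.
\]
By $U(f)$ invariance, we may regard them as $4\times4$ matrices.

\begin{lemma}\label{lem:sym}
Let $\rho$ be symmetric and admissible, on a torus as in Proposition \ref{prp:step}. Up to errors $O(\delta h^{-4}M^C)$, the kernel $W$ is $2\Z^3$-periodic in the norm of (\ref{eq:Wex}), and $w=\nu\gamma_0$. If (S3) holds, then $\nu=O(\delta h^{-4}M^C)$. If $|\nu|\leq\delta h^{-3}$, then $w_i=u_i\gamma_i+O(\delta h^{-3})$, with real $|u_i|\leq\delta$.
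\end{lemma}
\begin{proof}
The maps (S0), (S1) and the squares of (S2) preserve $\bar\jmath\jmath$. They are therefore symmetries of $\rho(1,\cdot)$ and of $W^{\rm ex}$. By (\ref{eq:Wex}), they are symmetries of $W$ within the stated error.

The maps (S2) and (S3) reverse the sign of $\bar\jmath\jmath$. By (\ref{eq:hat}), each of them sends $\rho(1,\cdot)$ to a constant multiple of
\begin{equation}\label{eq:dual}
\int d\xi\;\rho(1,\xi)\,e^{\frac12(\bar\Xi-\bar\xi)(\Xi-\xi)}\;.
\end{equation}
The symbol of $1-2D_v$ is $(q^2-\hat p)/(q^2+\hat p)$, which is unitary. So $\mathcal B=(1-2D_v)^{-1}$ has a rapidly decaying kernel. The stationary point of the Gaussian in (\ref{eq:dual}) is $\xi=\mathcal B\Xi$, and its value is $-\bar\Xi D_v\mathcal B\Xi$. This is also the image of the Gaussian of $\rho$ under the symmetry, since $-T_i^{-1}D_vT_i=-D_v^T=D_v\mathcal B$.

Evaluate (\ref{eq:dual}) as in Section \ref{sec:fluct}. Use the new blocks but the old lattice, truncations of $\mathcal B$ and $(D_v-\frac12)^{-1}$ in place of $\cA$ and $\mathcal S$, and weight $1$ for $\Xi$. There is no flux, no term $\mathcal V_B$ is needed, and the Jacobian is a nonzero constant.

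In the resulting polymer sum, the quadratic parts of the small old polymers give the kernel $\mathcal BW\mathcal B$. Their terms of degree at least four contribute $O(\delta h^{-4}M^C)$, and everything else contributes $O(\delta^2M^C)$. Applying the argument for (\ref{eq:Wex}) to both sides, we find
\[
-T_i^{-1}W(\cdot+e_i,\cdot+e_i)\,T_i=\mathcal BW\mathcal B+O(\delta h^{-4}M^C)\;.
\]
Under (S3), the same holds with $-W^T$ on the left.

Now $\mathcal B(p)=1+O(p)$. So $w$ anticommutes with $T_1,T_2$ within the error, and so do the $w_i$, with an additional error $O(|w|)$. The matrices that anticommute with $T_1$ and $T_2$ are spanned by $\gamma_0,\gamma_1,\gamma_2,T_1T_2$. Their parities under conjugation by $(R_1,R_2)$ are $(+,+)$, $(-,+)$, $(+,-)$, $(-,-)$. By (S1), the moments $w,w_0,w_1,w_2$ have parities $(+,+)$, $(+,+)$, $(-,+)$, $(+,-)$. This determines their form, and $|w_i|\leq Cb\delta h^{-2}$ gives the bound on $u_i$. Under (S3), $w=-w^T$ within the error, whereas $\gamma_0$ is symmetric.
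\end{proof}

\subsection{Proof of Proposition \ref{prp:step}}\label{sec:contr}

Choose $v'_i=v_i-u_i$. By (\ref{eq:second}), it remains to bound the sum of the single pieces (a) with support $B^+$. For these, $B^+$ is a flat box, so we may take $U=1$. Replacing $e^{\mathcal V_B}-1$ by $\mathcal V_B$ costs $\delta^2M^C$, and then the constant terms cancel.

The terms with at least one contraction of $\zeta$ contain two old variables replaced by forms of norm at most $M^C$. They are bounded by $\delta h^{-2}M^C$, and their quadratic kernels by $\delta h^{-4}M^C$. In the other terms we simply substitute $\xi=\cA\Xi$.

By (\ref{eq:smooth}), the monomials of degree at least four contribute at most
\[
C(Mb')^3\,\delta\,\big(h'/(Mh)\big)^4\;.
\]
The quadratic part is
\[
\sum_{x,y}\chi_B(x)\,\bar\xi(x)\big(W+D_{v'}[1]-D_v[1]\big)(x,y)\,\xi(y)\;.
\]
Within the error of Lemma \ref{lem:sym}, $W(x,x+z)$ is its average over $x$ plus terms that oscillate as $(-1)^{a\cdot x}$, with $a\in\{0,1\}^3\setminus\{0\}$. In the oscillating terms, we sum by parts twice and gain $M^{-2}$. In the average, we expand $\xi(y)$ around $x$, with a second order remainder that also gains $M^{-2}$. The zeroth and first moments are $O(\delta h^{-3})$, by Lemma \ref{lem:sym} and the choice of $v'$. So the quadratic part is at most
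\[
C(Mb')^3\,h'^2M^{-2}\big(\delta h^{-2}b^2M^{-2}+\delta h^{-3}\big)\;.
\]

Since $h'/h=M^{1/200}$, the sum of all these bounds is at most $Cb'^5\delta M^{-1+1/50}+\delta M^C/h$. By (\ref{eq:hier}), this is less than $\frac12\delta'A'^{-|B^+|}$. This proves (\ref{eq:Kbd}) on the new scale.

For constant $\Xi$ we have $\cA\Xi=\Xi/M$, up to a negligible error. Thus the quadratic part above has averaged zeroth moment $M^3M^{-2}w$ on the new lattice. All other contributions to $\nu'$ are $O(\delta h^{-4}M^C)$. This proves the bound on $\nu'$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Start from $\rho_0$, with $\ell_0=\ell$, and apply (\ref{eq:block}) as long as the torus has at least $10^3$ new blocks per side. Let $k_*$ be the last scale. We have $\ell_{k+1}=M_k\ell_k$ and $\delta_k=(\ell_0\ell_k)^{-1/2}$, so that
\[
\ell_k^{-1}\leq\delta_k\leq\ell_k^{-1/2}\;.
\]
Also, $\ell_{k_*}\to\infty$ as $L\to\infty$.

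\subsection{Choice of the chemical potential}

Put $\bar\nu_k=\delta_kh_k^{-3}$. By Proposition \ref{prp:first} and continuity, there is an interval $I_0$ of values of $\mu$ on which $|\nu_0|\leq\bar\nu_0$, with $\nu_0=\mp\bar\nu_0$ at its endpoints.

Suppose that $I_k$ has the same property on scale $k$. By Proposition \ref{prp:step}, $\rho_{k+1}$ is admissible on $I_k$. At the endpoints, $\nu_{k+1}$ has opposite signs and modulus greater than $\bar\nu_{k+1}$. The maps (\ref{eq:block}) do not depend on $\mu$, so $\nu_{k+1}$ is continuous, and we find $I_{k+1}\subset I_k$. For odd $f$, choose $\mu_L\in I_{k_*}$. For even $f$, take $\mu_L=0$; then Lemma \ref{lem:sym} gives $|\nu_k|\leq\bar\nu_k$ before each step.

In both cases all $\rho_k$ are admissible, and $|v_k-v_{k_*}|\leq2\delta_k$.

\subsection{The last scale and the filling}

On the last scale, the torus has side $m\leq M^2$.

\begin{lemma}\label{lem:last}
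On the last scale, $\mathcal Z\neq0$. Suppose that $\|F(U)\|_m\leq\lambda$ for flat $U$, and $\|F(U)\|_m\leq\lambda e^{-\kappa/2}$ otherwise. Then
\[
\Big|c\sum_U\int d\xi\,e^{-\bar\xi D_v[U]\xi}F(U,\xi)\Big|\leq\lambda M^C|\mathcal Z|\;.
\]
\end{lemma}
\begin{proof}
The flat fields form eight gauge classes of equal size, which correspond to periodic or antiperiodic conditions in each direction. For them we may replace $D_v[U]$ by the untruncated operator, at the price of a factor negligibly close to $1$ in norm.

In the periodic class, add to $D_v$ the projection $\Pi$ on the constants, and insert $e^{\bar\xi\Pi\xi}$, which has norm at most $m^C$. In all classes the covariance then has operator norm at most $Cm$, so the Gram--Hadamard bound applies with weight $m$. The determinant is positive, and its logarithm is
\[
2f\sum_{p\neq0}g(p)\;,\qquad g(p)=\log\frac{\sum_iv_i^2p_i^2}{q(p)^4+\sum_iv_i^2p_i^2}\;.
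\]
Decompose $g$ smoothly into dyadic shells $|p|\sim2^{-j}\geq1/m$. By Poisson summation, the sum over a shell differs from $(m/2\pi)^3$ times its integral by $O(2^jm^{-1}\log m)$. The remaining region contributes $O(\log m)$ to both. So the eight determinants agree up to factors $m^C$, and they are at least $e^{-Cm^3}$.

The fields that are not flat contribute at most $\lambda|c|e^{Cm^3-\kappa/2}$, which is negligible in comparison, since $\kappa=M^{10}$.

For $F=\cG$ and flat $U$, we have $\|\cG-1\|_h\leq Cm^3\delta$. The term $1$ integrates to zero in the periodic class. Hence $\mathcal Z$ is $c$ times the class size times the sum of the other seven determinants, times $1+O(\delta M^C)$. The claim follows.
\end{proof}

To prove (i), replace $\mu$ by $\mu+s/\beta$, where $s^2=0$ and $s$ has weight $1/100$. Multiply every finite range kernel of the construction, including $D_v[U]$ and $\cQ$, by $e^{s(\tau-\tau')/\beta}$, with times measured in the units of Section \ref{sec:first}. This amounts to a flat background connection. The blocking still preserves the partition function.

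On a polymer that does not wind around the time circle, the connection is removed by rescaling the fields by $e^{\pm s\tau/\beta}$. By induction, the activity of such a polymer is the one for $s=0$, up to this rescaling. So we may use the same constants $c_k$ and $v_k$ as for $s=0$. The single pieces (a) live on boxes, where the rescaling at most doubles the field weight, which does not affect their bounds. All other estimates use only the norms of the kernels.

Thus $\rho_{k_*}$ has the form (\ref{eq:adm}), (\ref{eq:Kbd}), with $c$ independent of $s$. Lemma \ref{lem:last}, applied to the coefficient of $s$, gives
\[
\big|\langle N\rangle-fL^2/2\big|=|\partial_s\log\mathcal Z|\leq M^C\leq L^{1/2}\;.
\]
By translation invariance, this proves (i). Property (ii) follows from Proposition \ref{prp:dens}, since $\mu_L$ and $\varepsilon_0$ are small for large $\ell$.

\subsection{Insertion of observables}

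Let $\E_v$ be the Gaussian expectation on $\Z^3$ with covariance $D_v^{-1}$. Its Gram constant is bounded, since $1/|p|$ is integrable. In the notation of Section \ref{sec:fluct}, the sum of $\cA\Xi$, with $\Xi$ distributed according to $\E_{v'}$, and of the fluctuation field has covariance $D_{v'}^{-1}$, up to truncation errors. Interpolating between covariances and using the Gram--Hadamard bound, we get, for $F$ localized in a box of at most $C$ new blocks,
\begin{equation}\label{eq:free}
\E_{v'}\int d\zeta\,e^{-\bar\zeta\zeta}\,F\big(\xi(\Xi,\zeta)\big)=\E_vF+O(\delta\|F\|_h)\;.
\end{equation}

Let $s^2=0$. A \emph{marked weight of size $\lambda$} is the coefficient of $s$ in (\ref{eq:adm}), with activities $K+sK^\bullet$. Here $K^\bullet(X)$ vanishes unless $X$ contains a given point, and satisfies (\ref{eq:Kbd}) with $\lambda$ in place of $\delta$.

\begin{lemma}\label{lem:mark}
On a fixed scale $k$, the total integral of a marked weight, divided by $\mathcal Z$, equals
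\[
\mathcal I+O(\lambda\delta_k^{1/2})+o(1)\;,\qquad\mathcal I=\sum_{X\text{ small}}\E_vK^\bullet(X,1)\;,
\]
where $o(1)\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Give $s$ the weight $\delta/\lambda$, insert $1=e^{s\mathcal I}(1-s\mathcal I)$, and perform one step. Assign to $-s\mathcal I$ and to the small marked polymers without flux the support $B^+$, where $B$ contains the marked point.

In the sum of these single pieces, the nonconstant terms gain $C(h'/(Mh))^2$ by (\ref{eq:smooth}), or $M^Ch^{-2}$ if they contain a contraction. The constant term is $O(\lambda M^Ch^{-2})$. All other contributions are $O(\lambda\delta M^C)$. Hence the new marked weight has size $\lambda/M$, and $\mathcal I'=O(\lambda\delta M^C)$ by (\ref{eq:free}).

Iterate. The constants extracted after the first step sum to $O(\lambda\delta_k^{1/2})$. By Lemma \ref{lem:last}, the final remainder is at most $\lambda\,(\ell_k/\ell_{k_*})\,\ell_{k_*}^{1/2}$, which tends to zero.
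\end{proof}

Now insert $(1+s_1\cO_1(\bx_1))(1+s_2\cO_2(\bx_2))$ in the trace, with commuting $s_1,s_2$ and $s_a^2=0$. Let $d=|\bx_1-\bx_2|$. On scale $k$, let $\check u$ be the inverse Fourier transform on $\R^3$ of the function $u$ in (\ref{eq:A}), with velocities $v_k$, and set
\[
\varphi(\bx)=\sum_Y\check u(\bx/\ell_k-Y)\,\xi(Y)\;,\qquad\bar\varphi(\bx)=\sum_Y\bar\xi(Y)\,\check u(Y-\bx/\ell_k)\;.
\]
We truncate these sums at range $r$, and make them covariant with respect to a site nearest to $\bx/\ell_k$.

\begin{lemma}\label{lem:src}
As long as $d\geq100\,b_k\ell_k$, the weight with sources is
\[
\rho_k=c_k\,e^{s_1e_1+s_2e_2}(1+s_1V_1)(1+s_2V_2)\,e^{-\bar\xi D_{v_k}[U]\xi}\,\cG\;,\qquad V_a=\ell_k^{-2}\,\bar\varphi(\bx_a)J_{a,k}\,\varphi(\bx_a)\;,
\]
with constants $e_a$, and with activities $K+s_1K^1+s_2K^2+s_1s_2K^{12}$. The term $K^a$ is marked at $\bx_a$ and has size $\ell_k^{-2}\delta_k^{1/3}$. The term $K^{12}$ is marked at both points and has size $\ell_k^{-4}\delta_k^{1/3}$.

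The matrices $J_{a,k}$ depend only on $\cO_a$ and $\bx_a$. If the other source is absent, they are defined up to scale $k_*$. Moreover $J_{a,0}=\pm4E_{yz}$ for $\cO_a=\cO^{yz}$, and $|J_{a,k+1}-J_{a,k}|\leq\delta_k^{1/3}$.
\end{lemma}
\begin{proof}
Give $s_a$ the weight $\ell_k^2\delta_k^{2/3}$. The claim is then that $s_aK^a$ and $s_1s_2K^{12}$ satisfy (\ref{eq:Kbd}) with $\delta$ and $\delta^{5/3}$, respectively.

\emph{First scale.} By Wick's rule, the sources add terms to the exponent of Section \ref{sec:first}. They are built from $\cN^{-1}$, with one or both ends at the sources. The walk expansion applies to them, with an extra factor $\ell^C$, since $(1+\cD_B)^{-1}$ maps a delta function to an exponentially localized $L^2$ function. The term with $G_0$ cannot join the two sources.

In a good region, $(G_0\cQ^T\Xi)(\bx)$ is $2\ell^{-1}$ times the component $x\bmod2$ of $\varphi(\bx)$, with relative error $O(1/\ell)$. The same holds for the barred field. So the term with $G_0$ is $s_aV_a$, plus a constant $s_ae_a$, plus a remainder of norm at most $\delta^{3/2}$. Factor out $(1+s_aV_a)e^{s_ae_a}$, and treat the remainder as a new piece. In a bad region the remainder is at most $\ell^C$, and is absorbed by (\ref{eq:fluxpiece}). A cluster that contains both sources has a negligible piece, or at least three pieces. This gives the claim for $k=0$.

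\emph{Inductive step.} Let $B_a$ be the new block that contains $\bx_a$. Factor out $(1+s_aV_a')e^{s_a(e_a'-e_a)}$. This produces the pieces $-s_aV_a'$ and $-s_a(e_a'-e_a)$. Give them the support $B_a^+$, and do the same for $s_aV_a$ and for the small $K^a(X)$ without flux. With the new weight of $s_a$, Lemma \ref{lem:cluster} holds with $z=\delta^{2/3}h^3$, and $z^2\ll\delta'$.

Consider the sum of the single pieces on $B_a^+$. Choose $e_a'$ so that its constant term vanishes. Choose $J_{a,k+1}-J_{a,k}$ to be $\ell_k^2$ times the sum of the quadratic kernels $K_2^a(X)(x,y)$, over all $x,y$ and all small $X$.

By (\ref{eq:A}), $V_a(\cA\Xi)$ is the new bilinear with the matrix $J_{a,k}$, up to a relative error $O(\delta)$. On a small marked polymer, $\cA\Xi=M^{-1}\varphi'(\bx_a)+O(bh'M^{-2})$. So the rest of $K^a$ gains
\[
CbM^{-3}(h'/h)^2+CM^{-4}(h'/h)^4+M^Ch^{-2}\;,
\]
where the three terms come from quadratic monomials, higher monomials and contractions. This is much smaller than the required factor $M^{-2-1/6}A'^{-C}$.

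Finally, the sources are at least $100$ new blocks apart. A cluster that contains both has a large old polymer, a negligible piece, or at least three pieces. Since $z^3\ll\delta'^{5/3}$, the bound on $K^{12}$ follows. Setting one source to zero commutes with the construction, so $J_{a,k}$ does not depend on the other source.
\end{proof}

\subsection{The long distance asymptotics}

Fix a large $d$, and let $k$ be the last scale with $d\geq100\,b_k\ell_k$. Then $d\leq M_k^2\ell_k\leq\ell_k^2$. The factor $e^{s_1e_1+s_2e_2}$ does not affect the truncated correlation, so we drop it.

Perform one more step, without extracting anything from the sources. Add to the support of every piece with a source a fixed box of at most $C$ new blocks, which contains both points. The coefficients of $s_1$, $s_2$ and $s_1s_2$ are then marked weights. Their sizes are $\ell_k^{-2}h^2M^C$ for the first two, and $\ell_k^{-4}h^4M^C$ for the third. Their leading terms are the fluctuation integrals of $V_1$, $V_2$ and $V_1V_2$. By Lemma \ref{lem:src}, the other terms have sizes $\ell_k^{-2}\delta_k^{3/10}$ and $\ell_k^{-4}\delta_k^{3/10}$, respectively. Lemma \ref{lem:mark} and (\ref{eq:free}) give
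\[
\langle\cO_1(\bx_1);\cO_2(\bx_2)\rangle_{\beta,\mu_L,L}=\E_{v_k}[V_1;V_2]+O(\ell_k^{-4}\delta_k^{3/10})+o(1)\;.
\]

The covariance of $\varphi$ has symbol
\[
u\,D_v^{-1}u=\frac1{\hat p}-\frac1{q^2+\hat p}\;.
\]
The second term is a smooth symbol, so its kernel is negligible at distance $d/\ell_k\geq100\,b_k$. Let $\mathfrak g_v$ be the kernel of $1/\hat p$ on $\R^3$. It is odd and homogeneous of degree $-2$. Replacing $v_k$ and $J_{a,k}$ by their values on the last scale costs $O(d^{-4}\delta_k^{1/3})$. Also, $\ell_k^{-4}\delta_k^{3/10}\leq d^{-4}\delta_k^{1/4}\leq d^{-4-1/16}$.

Take the limits of $v_{k_*}$ and of all the matrices $J_{k_*}$ along a free ultrafilter on the given subsequence. We obtain, uniformly in the positions,
\begin{equation}\label{eq:almost}
\langle\cO(\bx);\cO'(\by)\rangle=f\,\tr\big[J_\cO(\bx)\,\mathfrak g_v(\bx-\by)\,J_{\cO'}(\by)\,\mathfrak g_v(\bx-\by)\big]+O\big(|\bx-\by|^{-4-1/16}\big)\;.
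\end{equation}
The matrices $J_{\cO^{yz}}(\bx)$ are within $C\delta_0^{1/3}$ of $\pm4E_{yz}$, and $v$ is within $2\delta_0$ of $(1,1,1)$.

Since the blocks break translation invariance, we must still show that $J_\cO(\bx)$ does not depend on $\bx$. Fix $\ba\in\R\times2\Z^2$. The left side of (\ref{eq:almost}) takes the same value at $(\bx,\by+j\ba)$ and at $(\bx+\ba,\by+(j+1)\ba)$. Average over $j=1,\dots,j_0$, multiply by $|\by|^4$, and let $\by\to\infty$ along the time axis. Then let $j_0\to\infty$. Along subsequences, we get
\[
\tr\big[\big(J_\cO(\bx)-J_\cO(\bx+\ba)\big)\gamma_0\bar J_{\cO'}\gamma_0\big]=0\;,
\]
where $\bar J_{\cO'}$ is a limit of averages of $J_{\cO'}$. The sixteen matrices $\bar J_{\cO'}$ are close to $\pm4E_{yz}$, so they form a basis. Hence $J_\cO(\bx+\ba)=J_\cO(\bx)$.

For $\cO=\cO'=n_0$, the main term in (\ref{eq:almost}) is a nonzero quadratic form divided by $(\sum_ix_i^2/v_i^2)^3$, where $x_0=\tau$. The state is invariant under $x_1\leftrightarrow x_2$, so $v_1=v_2$. Restore the unit of time, put $v_F=2t\,v_1/v_0$, and absorb a factor $1/v_0$ in each $J_\cO$. This proves (iii), if $\ell$ is large enough in terms of $\theta$.

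For $x=0$ and $\cO=\cO'=n_0$, the main term in (\ref{eq:main}) is $f\tr[(J_{n_0}\gamma_0)^2]/(16\pi^2v_F^4\tau^4)$. The trace is close to $16$, which proves (iv). \qed

\section{Proof of Proposition \ref{prp:dens}}\label{sec:prop}

We return to the original units. Let $\mathsf D=\sum_\Lambda(1+B_\Lambda)/2$ count the defects, and put $e_0=1+ft\,e(\emptyset)$. Approximate $|E|$ uniformly by polynomials. This shows that the fermionic ground state energy in any background on $\Gamma_L$ is $ftL^2e(\Phi)+o(L^2)$, uniformly in the background, where $\Phi$ is the periodic lift of its defects. By (\ref{eq:tc}),
\begin{equation}\label{eq:lower}
H|_{\varepsilon=0}\geq e_0L^2+(ft\Delta_*-2)\,\mathsf D-o(L^2)\;.
\end{equation}

The entropy is at most $(f+2)L^2\log2$, and $0\leq N\leq fL^2$. So the Gibbs variational principle gives
\[
\langle H\rangle_{\beta,\mu,L}\leq\langle\Psi,H\Psi\rangle+\mathfrak eL^2
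\]
for every normalized physical vector $\Psi$. We take for $\Psi$ the Gauss projection of a fixed background, tensored with its lowest fermionic state of even parity. The parity constraint changes the energy by $O(1)$. The electric term has zero expectation in $\Psi$, because it changes the fluxes.

For $t>t_c$, use a $\pi$-flux background, which has energy $e_0L^2+o(L^2)$. If $e$ is an edge of $\Lambda$, then $X_e$ and $B_\Lambda$ are anticommuting involutions. Hence $\langle X_e\rangle^2\leq1-\langle B_\Lambda\rangle^2\leq4\varrho$. There are $2L^2$ edges, so (\ref{eq:lower}) gives the first bound.

For $t<t_c$, (\ref{eq:tc}) provides a periodic pattern whose energy per site is $e_0-c$, with $c>0$. It can be placed on $\Gamma_L$ at a cost $O(L)$. Use (\ref{eq:lower}) with $\Delta_*\geq0$, and bound the electric term by $2|\varepsilon|L^2$. This gives the second bound. \qed

\end{document}
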